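\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,amsmath}
\usepackage{hyperref}
\usepackage[top=1in, left=1in, right=1in, bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title[Obstacle problems for the $p$-Laplacian]{Free Boundary Regularity in One- and Two-Phase Obstacle Problems for the $p$-Laplacian with Large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension, for all large $p$, the free boundary in the two-phase obstacle problem for the $p$-Laplacian consists of two $C^1$ graphs near every two-phase point. In the one-phase problem the free boundary is $C^{1,\gamma}$ near every point where the thickness of the contact set exceeds $C\sqrt{(n+\log p)/p}$. The proofs use barriers for the linearized equation in place of convexity and monotonicity formulas.
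\end{abstract}

\maketitle

\section{Introduction}

Allen, Kriventsov and Shahgholian \cite{AKS} extended the boundary Harnack principle with right hand side of \cite{AS} to the $p$-Laplacian, with free boundary problems in view. Here we study the regularity of the free boundary itself, for weak solutions $u\in W^{1,p}(B_1)$ of
\begin{equation}\label{e:main}
 \Delta_p u=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}}\qquad\text{in } B_1\subset\R^n,\quad n\geq2 .
\end{equation}
The coefficients $\lambda_\pm$ are positive Lipschitz functions on $\overline B_1$. This is the two-phase obstacle problem. When $u\geq0$ it is the usual obstacle problem, and we then set $\lambda_-=\lambda_+$.

Roughly speaking, a boundary Harnack principle gives a $C^{1,\gamma}$ free boundary once the derivatives of $u$ in an open cone of directions are known to be nonnegative. The difficulty lies in finding this cone. For $p=2$ and $u\geq 0$, Caffarelli \cite{C77,C98} obtained it from the convexity of global solutions, at every point where the contact set is thick. For $p=2$ and two phases, Shahgholian, Uraltseva and Weiss \cite{SUW} obtained it from monotonicity formulas. They showed that the free boundary consists of two $C^1$ graphs near each \emph{branch point}, meaning a point of $\partial\{u>0\}\cap\partial\{u<0\}$ where $\nabla u=0$. For $p\neq2$ the equation loses its ellipticity at exactly these points, and neither argument carries over.

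For the one-phase problem, optimal growth and porosity were proved in \cite{KKPS}, and finiteness of the $(n-1)$-dimensional measure of the free boundary for $p>2$ in \cite{LS}; see \cite{ALS,FKR} for nonzero obstacles. For the two-phase problem, Edquist and Lindgren \cite{EL} proved growth and measure estimates when $p$ is close to $2$; see also \cite{AU}. Optimal growth for $p>2$ now follows from the recent work on the $C^{p'}$ conjecture \cite{MWZ,LO}. These results do not say whether the free boundary is a graph near a given degenerate point.

We prove two theorems. The first extends the theorem of \cite{SUW} to all large $p$, with no assumption on the point.

\begin{theorem}\label{t:two}
There is $p_0=p_0(n)$ such that the following holds if $p\geq p_0\,(1+\sup|\log(\lambda_+/\lambda_-)|)$. Let $u$ solve \eqref{e:main} and let $x^0\in B_1\cap\partial\{u>0\}\cap\partial\{u<0\}$. Then near $x^0$ the sets $\partial\{u>0\}$ and $\partial\{u<0\}$ are $C^1$ graphs in a common direction. If $\nabla u(x^0)=0$, there is a unit vector $e$ such that, as $r\to0$,
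\[
 \frac{u(x^0+rx)}{r^{p'}}\longrightarrow \frac1{p'}\Big(\lambda_+(x^0)^{\frac1{p-1}}(x\cdot e)_+^{p'}-\lambda_-(x^0)^{\frac1{p-1}}(x\cdot e)_-^{p'}\Big)
\]
in $C^1_{\rm loc}(\R^n)$, where $p'=p/(p-1)$.
\end{theorem}

For the second, let $r\delta_r(x^0)$ be the radius of the largest ball in the convex hull of $\{u=0\}\cap B_r(x^0)$.

\begin{theorem}\label{t:one}
There is an absolute constant $C_*$ with the following property. Let $u\geq0$ solve \eqref{e:main}, let $x^0\in B_1\cap\partial\{u>0\}$, and assume that
\[
 \limsup_{r\to0}\delta_r(x^0)>C_*\sqrt{\frac{n+\log p}{p}} .
\]
Then near $x^0$ the free boundary is a $C^{1,\gamma}$ graph for some $\gamma>0$.
\end{theorem}

The hypothesis holds if the upper density of $\{u=0\}$ at $x^0$ exceeds $n$ times the right hand side. It also holds if the contact set is a Lipschitz subgraph with constant $L$ and $p\geq C(1+L^2)(n+\log p)$. In particular, no flatness is assumed.

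The proofs have four components.
\begin{description}
 \item[A] A criterion for a derivative of $u$ to be nonnegative, with constants that stay bounded as $p\to\infty$.
 \item[B] A barrier built from the map $x\mapsto x-u\nabla u$.
 \item[C] A lower bound on the derivative of a flat solution when the right hand side is not too small.
 \item[D] An approximation by $p$-harmonic functions when it is.
\end{description}
Component (A) also gives a boundary Harnack principle for the derivatives of $u$. These solve a degenerate linear equation with right hand side, which is not among the equations treated in \cite{AKS}.

\begin{theorem}\label{t:bhp}
Let $p\geq32n$, let $u\geq0$ solve \eqref{e:main}, and let $0\in\partial\{u>0\}$. Assume that $u_n\geq c_0|\nabla u|$ near $0$ for some $c_0>0$. Then there are $C,\gamma>0$ such that
\[
 \osc_{B_r(z)\cap\{u>0\}}\frac{u_i}{u_n}\leq Cr^\gamma
\]
for all $i$, all small $r$, and all $z\in\partial\{u>0\}$ near $0$. In particular, the free boundary is a $C^{1,\gamma}$ graph near $0$.
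\end{theorem}

We do not reach all $p>2$, and for fixed $p$ we do not decide whether the threshold in Theorem \ref{t:one} can be replaced by zero, as it can for $p=2$. Component (D), and so Theorem \ref{t:two}, uses an estimate from a recent preprint of Nystr\"om \cite{N}, stated as Theorem \ref{t:nystrom} below. Theorems \ref{t:one} and \ref{t:bhp} use only classical results.

\section{A Metatheorem}\label{s:meta}

From now on $p\geq32n$ and $\alpha=1/(p-1)$, so that $p'=1+\alpha$. We write $f$ for the right hand side of \eqref{e:main}, $u_e=e\cdot\nabla u$ for $e\in\R^n$, and
\[
 q=|\nabla u|,\qquad X=q^{p-2}\nabla u,\qquad \Sigma=\{u=0,\ \nabla u=0\}.
\]
We use the following standard facts.
\begin{enumerate}
\item[(R1)] Solutions with bounded right hand side satisfy interior $C^{1,\gamma}$ estimates \cite{D,T}, and nonnegative ones satisfy the Harnack inequality \cite{S}.
\item[(R2)] In $\{q>0\}$ we have $u\in W^{2,2}_{\rm loc}$, and $u$ is smooth there wherever $f$ is locally constant.
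\item[(R3)] In $\{u\neq0\}$, where $f$ is locally Lipschitz, $q^{(p-2)/2}\nabla u\in W^{1,2}_{\rm loc}$ (see \cite{BS}). Hence in this set $X\in W^{1,2}_{\rm loc}$ and $q^{p-2}|D^2u|^2\in L^1_{\rm loc}$. Since $\dv X=0$ a.e.\ on $\{X=0\}$, the set $\{u\neq0,\ q=0\}$ has measure zero.
\end{enumerate}

In $\{q>0\}$ put
\[
 \nu=\nabla u/q,\qquad \rho=q^{p-2},\qquad a=\nu\cdot\nabla q,\qquad b=\nabla q-a\nu,
\]
and let $T$ be the restriction of the quadratic form $D^2u$ to $\nu^\perp$. The linearized operator, divided by $p-1$, is
\[
 Lw=\dv(A\nabla w),\qquad A=\rho\,\big(\alpha I+(1-\alpha)\nu\otimes\nu\big).
\]
Note that $\tr A=\rho(1+(n-1)\alpha)\leq2\rho$. Within $\{q>0\}$ the zero set of $u$ is a $C^1$ hypersurface. Therefore $\nabla f=g+\nu\mu$ there, where $g=\pm\nabla\lambda_\pm$ in $\{\pm u>0\}$ and $\mu$ is $\lambda_++\lambda_-$ times surface measure on $\{u=0\}$.

We have $A\nabla u=X$ and $A\nabla u_e=\alpha\,\partial_eX$. Also $\dv(q^{-2}X)=q^{-2}(f-2\rho a)$. These give, in the sense of distributions in $\{q>0\}$,
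\begin{gather}
 Lu=f,\qquad L|u|\geq|f|,\qquad Lu^2=2uf+2\rho q^2\geq2\rho q^2,\label{e:Lu}\\
 Lu_e=\alpha\,(g\cdot e+(\nu\cdot e)\mu),\qquad Lx=\dv A=(1-\alpha)\frac{f\nu+2\rho b}{q}.\label{e:Lx}
\end{gather}
The chain rule for $L$ applies to $C^2$ functions of $(x,u,\nabla u)$, because these arguments are continuous, belong to $W^{1,2}_{\rm loc}$, and are mapped by $L$ to measures. For $k\geq1$ it gives
\begin{equation}\label{e:Lq}
 Lq^k\geq kq^{k-2}\rho\,\big(|b|^2+\alpha|T|^2+(k-1)a^2\big)+\alpha kq^{k-1}(\mu-|g|).
\end{equation}
Equation \eqref{e:main} reads $\rho(a+\alpha\tr T)=\alpha f$, so by the Cauchy--Schwarz inequality
\begin{equation}\label{e:cs}
 \rho\,(a^2+\alpha|T|^2)\geq\frac{f^2}{2p^2\rho}.
\end{equation}

\begin{definition}
A solution of \eqref{e:main} in a neighborhood of a closed ball $\overline B$ is \emph{$\kappa$-normalized in $B$} if $q\leq1$ and $\lambda_\pm\geq\kappa\geq|\nabla\lambda_\pm|$ in $B$, where $\kappa>0$. A number $q_0\in(0,1]$ is \emph{admissible} if $q_0^{p-4}\leq\kappa/p^3$.
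\end{definition}

For a normalized solution we have $|g|\leq|f|$ a.e.\ in $\{q>0\}$. Thus in a ball $B_1(z)\subset B$,
\begin{equation}\label{e:basic}
 L\big(2|x-z|^2\big)\leq8\rho+\frac{4|f|+8\rho|b|}q,\qquad
 Lq^2\geq2\rho|b|^2+\frac{f^2}{p^2\rho}+2\alpha q\mu-2\alpha|f| .
\end{equation}
If $q_0$ is admissible, then
\begin{equation}\label{e:small}
 \frac{\rho}{q^2}\leq\frac{|f|}{p^3}\quad\text{and}\quad\frac{f^2}{p^2\rho}\geq\frac{p|f|}{q}\qquad\text{a.e.\ in }\{0<q\leq q_0\}.
\end{equation}
So the right hand side makes $q^2$ a very strong subsolution exactly where $L$ degenerates. The next lemma allows us to ignore the critical points outside $\Sigma$.

\begin{lemma}\label{l:mp}
Let $u$ solve \eqref{e:main} near the closure of a bounded open set $D$. Let $Z=G(x,u,\nabla u)$, where $G(x,s,\xi)$ is locally Lipschitz, and $C^2$ for $s\neq0$. Assume that $LZ\leq-c<0$ in $D\cap\{q>0,\ Z<0\}$, and that $Z\geq0$ on $\partial D\cup(D\cap\Sigma)$. Then $Z\geq0$ in $D$.
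\end{lemma}

\begin{proof}
Fix $t>0$. The function $\phi=(-Z-t)_+$ has compact support in $D\setminus\Sigma$. Let $\chi=\min\{1,(q/\delta-1)_+\}$. Testing with $\phi\chi$ and dropping the term $-\chi A\nabla\phi\cdot\nabla\phi$, we get
\begin{equation}\label{e:test}
 c\int\phi\chi\leq\int\phi\,A\nabla Z\cdot\nabla\chi .
\end{equation}
Choose $\zeta\in C_c^\infty(D\cap\{u\neq0\})$ equal to $1$ near $\operatorname{supp}\phi\cap\{q=0\}$. Let $\psi_i(x)$ be $\zeta(x)$ times the value of $(-G-t)_+G_{\xi_i}$ at $(x,u(x),0)$. This is a Lipschitz function. For small $\delta$ we have on $\{\delta<q<2\delta\}$
\[
 \Big|\phi A\nabla Z-\alpha\sum_i\psi_i\,\partial_iX\Big|\leq C|\zeta|\,(\rho+\rho q|D^2u|),\qquad|\nabla\chi|\leq\frac{2|D^2u|}q .
\]
By (R3), the error contributes $o(1)$ to \eqref{e:test} as $\delta\to0$. For the main term, test the equation $\dv\partial_iX=\partial_if$, which holds in all of $\{u\neq0\}$, with $\psi_i(1-\chi)$:
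\[
 \int\psi_i\,\partial_iX\cdot\nabla\chi=\int(1-\chi)\,(\partial_iX\cdot\nabla\psi_i+\psi_i\,\partial_if).
\]
This also tends to $0$ by (R3). Hence $\int\phi=0$, and $t$ was arbitrary.
\end{proof}

All three theorems pass through the following criterion. For $p=2$, statements of this kind go back to \cite{C98,CKS,SUW}. What matters here is that $\kappa$ may be exponentially small in $p$ while $q_0$ stays fixed.

\begin{theorem}\label{t:meta}
Let $u$ be $\kappa$-normalized in $B_2$, let $q_0$ be admissible, let $28/p\leq m\leq1$, and set $\eta=mq_0^2/24$. Suppose that $e\in\R^n$ satisfies $|e\cdot\nabla\lambda_\pm|\leq\kappa$ and
\[
 u_e\geq-1\ \text{ in }B_2,\qquad u_e\geq m\ \text{ in }B_2\cap\{|u|\geq\eta\}.
\]
Then $u_e\geq0$ in $B_1$.
\end{theorem}

\begin{proof}
Let $z\in B_1$ with $|u(z)|<\eta$. In $D=B_1(z)\cap\{|u|<\eta\}$ consider
\[
 Z=u_e+2|x-z|^2-\frac m4\Big(q^2+\frac{|u|}\eta+\frac{u^2}{\eta^2}\Big).
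\]
The assumptions give $Z\geq0$ on $\partial D$ and on $\Sigma$. At points of $\operatorname{supp}\mu$ where $Z<0$ we have $\nu\cdot e<mq/4$. So in $\{Z<0\}$ the singular part of $LZ$ is at most $\alpha(\nu\cdot e-mq/2)\mu\leq0$. We use \eqref{e:Lu}, \eqref{e:Lx}, \eqref{e:basic} and $8\rho|b|/q\leq\frac m2\rho|b|^2+32\rho/(mq^2)$ to find
\[
 LZ\leq\frac{5|f|}q+\frac{40\rho}{mq^2}-\frac{mf^2}{4p^2\rho}-\frac{6|f|}{q_0^2}-\frac{288\rho q^2}{mq_0^4}.
\]
Where $q\geq q_0$, the last two terms give $LZ\leq-|f|$. Where $q\leq q_0$, \eqref{e:small} gives $LZ\leq(6-mp/4)|f|/q\leq-|f|$. By Lemma \ref{l:mp} we have $Z(z)\geq0$, and so $u_e(z)\geq0$.
\end{proof}

\section{The One-Phase Problem}\label{s:one}

\subsection{Gradient estimates and boundary Harnack}

We first need a gradient bound with a good constant. It is an estimate of Modica type, proved by the usual $P$-function argument (compare \cite{CGS}).

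\begin{lemma}\label{l:modica}
Let $u\geq0$ solve \eqref{e:main} and let $0\in\partial\{u>0\}$. Then near $0$
\[
 q^{p-1}\leq2\lambda_+(0)\dist(\cdot,\{u=0\}).
\]
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_+(0)$. Let $M$ be the upper limit of $q^p/(p'u)$ as $x\to0$ in $\{u>0\}$, attained along a sequence $x^j$. By (R1), the functions $u(x^j+u(x^j)^{1/p'}x)/u(x^j)$ subconverge in $C^1(B_1)$. In particular $M<\infty$. The limit $v$ has $v(0)=1$. Near $0$ it satisfies $\Delta_pv=\lambda$ and $|\nabla v|^p\leq p'Mv$, with equality at $0$.

Suppose $M>0$, so that $v$ is smooth near $0$, and use the notation of Section \ref{s:meta} for $v$. Since $q^p-p'Mv$ has a maximum at $0$, we have $\rho a=\alpha M$ there. By \eqref{e:Lq},
\[
 0\geq L(q^p-p'Mv)\geq p(p-1)\rho^2a^2-p'M\lambda=p'M(M-\lambda).
\]
Thus $M\leq\lambda$. Returning to $u$, we have $q^p\leq2\lambda p'u$ near $0$. Hence $w=(p'u)^{1/p'}$ is Lipschitz there with constant $(2\lambda)^{1/p}$, and $q^{p-1}\leq(2\lambda)^{1/p'}w$ gives the claim.
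\end{proof}

The opposite bound holds for monotone solutions, with one phase or two.

\begin{lemma}\label{l:lower}
Let $u$ solve \eqref{e:main}, with $u(0)=0$ and $u_n\geq c_0q$ near $0$. Then there is $c>0$ such that $q^{p-1}\geq c\dist(\cdot,\{u=0\})$ near $0$.
\end{lemma}

\begin{proof}
Let $2s=\dist(x,\{u=0\})>0$. The function $V=u_n^{p-1}$ is a Lipschitz function of $X$, so $V\in W^{1,2}_{\rm loc}(B_{2s}(x))$. We have $\partial_nX=u_n^{2-p}A\nabla V$ a.e., and the eigenvalues of $u_n^{2-p}A$ lie in $[\alpha,c_0^{2-p}]$. Thus $V\geq0$ solves a uniformly elliptic equation with bounded right hand side $\partial_nf$. The Harnack inequality \cite[Theorems 8.17, 8.18]{GT} gives $\sup_{B_s(x)}V\leq C(V(x)+s^2)$. By the divergence theorem, $\sup_{B_s(x)}|X|\geq s\min\lambda_\pm/n$. Since $V$ is comparable to $|X|$, the claim follows for small $s$.
\end{proof}

We now pass from Theorem \ref{t:meta} to a boundary Harnack principle, in the manner of De Silva and Savin \cite{DS}.

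\begin{proof}[Proof of Theorem \ref{t:bhp}]
Near $0$ we have $\{u>0\}=\{x_n>\psi(x')\}$ with $\psi$ Lipschitz. Fix $R$ large in terms of $c_0$. Let $z$ be a free boundary point near $0$, and let $\omega(r)$ be the oscillation in the statement. For small $r$, Lemma \ref{l:modica} shows that
\[
 v(x)=\frac{u(z+rx)}{r\,(2\lambda_+(0)Rr)^\alpha}
\]
is $\kappa$-normalized in $B_R$ with $\kappa=1/(3R)$. Its coefficient has gradient at most $Cr$. Fix an admissible $q_0$, and take $\eta$ from Theorem \ref{t:meta} with $m=1$. The constants below do not depend on $z$ or $r$.

Let $m_1$ and $m_2$ be the infimum and supremum of $v_i/v_n$ in $B_R\cap\{v>0\}$, and write $\omega=m_2-m_1=\omega(Rr)$. The functions $v_i-m_1v_n$ and $m_2v_n-v_i$ are nonnegative in $B_R$. By Lemma \ref{l:lower}, one of them is at least $c\omega$ at the point $e_n$. Call it $v_e$, and note that $|e|\leq C$.

Every point of $B_2\cap\{v\geq\eta\}$ is joined to $e_n$ by a curve of bounded length in $B_{R/2}$ which stays at distance $c\eta$ from $\{v=0\}$. Near this curve $L$ is uniformly elliptic, by Lemma \ref{l:lower}, and $|Lv_e|\leq Cr$. The Harnack inequality gives $v_e\geq3c_1\omega-Cr$ in $B_2\cap\{v\geq\eta\}$.

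If $\omega\geq C'r$ with $C'$ large, Theorem \ref{t:meta} therefore applies to the vector $e/(c_1\omega)-e_n$. It gives $v_e\geq c_1\omega v_n$ in $B_1$. In either case
\[
 \omega(r)\leq(1-c_1)\,\omega(Rr)+C'r ,
\]
and iteration gives $\omega(r)\leq Cr^\gamma$. Finally, $m_1\leq u_i/u_n\leq m_2$ in $B_r(z)\cap\{u>0\}$ implies $-m_2\leq\partial_i\psi\leq-m_1$ a.e.\ in $\{|x'-z'|<cr\}$. Hence $\psi\in C^{1,\gamma}$.
\end{proof}

\subsection{A barrier}

For $z\in\R^n$ define
\[
 Q_z=|x-z|^2-2u\,(x-z)\cdot\nabla u+u^2=|x-u\nabla u-z|^2+u^2(1-q^2).
\]
If $u$ were the distance to a set, $x-u\nabla u$ would be the nearest point of that set. When $q\leq1$ we have
\begin{equation}\label{e:Qlower}
 Q_z\geq(|x-z|-|u|)^2 .
\end{equation}
The point of this function is that the leading terms of $LQ_z$ cancel where $q$ is close to $1$.

\begin{lemma}\label{l:barrier}
There are absolute constants $C_0,C_1$ with the following property. Let $u$ be $\kappa$-normalized in $B_1(z)$, with $|u|\leq2$ there, and let $8n/p\leq\epsilon\leq1/4$. Then
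\[
 \Phi_z=Q_z-\epsilon q^{1/\epsilon}-C_0\epsilon\,(|u|+u^2)
\]
satisfies $Q_z-C_1\epsilon\leq\Phi_z\leq Q_z$, and
\begin{equation}\label{e:LPhi}
 L\Phi_z\leq-\epsilon\,(|f|+q^p)
\end{equation}
in $B_1(z)\cap\{q>1-\epsilon\}$. If $\kappa\geq p^3e^{-\epsilon p/2}$, then \eqref{e:LPhi} holds in $B_1(z)\cap\{q>0\}$.
\end{lemma}

\begin{proof}
Take $z=0$ and write $x_\nu=x\cdot\nu$. From \eqref{e:Lx} and $\tr(AD^2u)=\alpha f$ we get
\begin{equation}\label{e:euler}
 L(x\cdot\nabla u)=(1+\alpha)f+\alpha\,x\cdot(g+\nu\mu).
\end{equation}
Moreover $A\nabla u\cdot\nabla(x\cdot\nabla u)=\rho q\,(q+ax_\nu+b\cdot x)$ and $u\mu=0$. Combining these with \eqref{e:Lu} and \eqref{e:Lx} gives the identity
\[
 LQ_0=2\rho\big(1-q^2+(n-1)\alpha\big)+\frac{2(1-\alpha-q^2)}q\,(fx_\nu+2\rho\,b\cdot x)-4\rho qax_\nu-2\alpha u\,(f+x\cdot g).
\]
Let $k=1/\epsilon\in[4,p/16]$ and $t=|1-\alpha-q^2|$. By \eqref{e:Lq} and \eqref{e:cs},
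\[
 L(\epsilon q^k)\geq q^{k-2}\rho\Big(|b|^2+\frac k2a^2\Big)+\frac{q^{k-p}f^2}{2p^2}-\alpha|f| .
\]
We absorb the terms in $a$ and $b$ by Young's inequality, and use $uf\geq0$ and $n\alpha\leq\epsilon$:
\begin{equation}\label{e:LQ}
 L(Q_0-\epsilon q^k)\leq\rho\Big(2(1-q^2+\epsilon)+\frac{4t^2+8\epsilon}{q^{k}}\Big)+\Big(\frac{2t}q+5\alpha\Big)|f|-\frac{q^{k-p}f^2}{2p^2}.
\end{equation}

Where $q\geq1-\epsilon$, both $t$ and $1-q^2$ are at most $2\epsilon$, and $q^{-k}\leq4$. So the right side of \eqref{e:LQ} is at most $C\epsilon(|f|+q^p)$.

Where $q\leq1-\epsilon$, the assumption on $\kappa$ gives $q^{p-k-2}\leq e^{-\epsilon p/2}\leq|f|/p^3$. The three terms in \eqref{e:LQ} are then at most $9|f|/p^3$, $3|f|/q$ and $-p|f|/(2q)$. Their sum is at most $\epsilon|f|$.

Since $L(|u|+u^2)\geq|f|+q^p$, the lemma follows by taking $C_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
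Take $x^0=0$, and set
\[
 \epsilon=\frac{8(n+\log p)}p,\qquad\delta=C_*\sqrt{\epsilon/8},\qquad r=\frac\delta{96}.
\]
The hypothesis forces $\delta<1$. So for $C_*$ large we have $\epsilon\leq1/4$, and hence $p\geq32n$. Replace $u$ by $u(Rx)/(R(4\lambda_+(0)R)^\alpha)$ for a suitable small $R$. By Lemma \ref{l:modica} and the hypothesis, we may assume that $u$ is $\frac15$-normalized in $B_2$ and that the convex hull of $\{u=0\}\cap B_r$ contains a ball $B_{\delta r}(y^0)$. Note that $\frac15\geq p^3e^{-\epsilon p/2}$.

Fix $z\in B_{\delta r/4}$. We claim that for every $y\in B_{\delta r/2}(y^0)$,
\begin{equation}\label{e:sphere}
 (x-y)\cdot\nabla u-u\geq8r^2-20Q_z\qquad\text{on }\partial B_1(z).
\end{equation}
The left side is at least $-4$, so we need only consider points $x$ with $Q_z\leq1/4$. At such a point $1/2\leq u\leq3/2$ by \eqref{e:Qlower}. Also $|x-z-u\nabla u|\leq1/2$, so $q\geq1/3$.

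If $y'\in\{u=0\}\cap B_r$, then $u(x)\leq|x-y'|$, and therefore
\[
 2u\,\big(u-(x-y')\cdot\nabla u\big)\leq Q_{y'}\leq2Q_z+2|y'-z|^2 .
\]
Hence $(x-y')\cdot\nabla u-u\geq-2Q_z-8r^2$. This inequality is affine in $y'$, so it holds for all $y'\in B_{\delta r}(y^0)$. Taking $y'=y+\frac{\delta r}2\nu$, and using $\delta rq/2\geq16r^2$, we obtain \eqref{e:sphere}.

Now let $Z=(x-y)\cdot\nabla u-u+20\Phi_z$. On $\partial B_1(z)$ we have $Z\geq8r^2-20C_1\epsilon\geq0$, if $C_*$ is large. On $\Sigma$ we have $Z=20|x-z|^2\geq0$. Since $u\geq0$ we have $\mu=0$, so \eqref{e:euler} and \eqref{e:LPhi} give $LZ\leq(3\alpha-20\epsilon)f\leq-\epsilon$. By Lemma \ref{l:mp}, $Z(z)\geq0$. As $u(z)\leq|z|\leq1/20$,
\[
 (z-y)\cdot\nabla u(z)\geq u(z)-20u(z)^2\geq0 .
\]
Thus $u_e\geq0$ in $B_{\delta r/4}$ for every $e\in B_{\delta r/4}(-y^0)$. After a rotation, Theorem \ref{t:bhp} applies.
\end{proof}

\section{The Two-Phase Problem}\label{s:two}

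At a branch point there is no analogue of Lemma \ref{l:modica} to start from. Once the gradient is normalized, the right hand side may be arbitrarily small. We first show that $u$ is nevertheless close to a linear function at suitable scales. We then treat large and small right hand sides separately.

\subsection{Growth estimates and flatness}

The function $\frac1{p'}(\kappa/n)^\alpha|x-z|^{p'}$ has $p$-Laplacian $\kappa$. Comparing it with $\pm u$ in $\{\pm u>0\}\cap B_r(z)$, and letting $z\to0$ within this phase, gives the usual nondegeneracy estimate. Namely, if $\lambda_\pm\geq\kappa$ and $0\in\partial\{\pm u>0\}$, then
\begin{equation}\label{e:nondeg}
 \max_{\partial B_r}(\pm u)\geq\frac1{p'}\Big(\frac\kappa n\Big)^\alpha r^{p'} .
\end{equation}

\begin{lemma}\label{l:flat}
Let $\eta\in(0,1)$ and $r=\eta/84$. There is $p_1=p_1(n,\eta)$ such that the following holds for $p\geq p_1$. Let $u$ be $\kappa$-normalized in $B_3$, and assume that
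\[
 \lambda_\pm\leq e^{p/p_1}\kappa,\qquad 0\in\partial\{u>0\}\cap\partial\{u<0\},\qquad\max_{\overline B_{1/p}}q\geq(3p)^{-2\alpha}.
\]
Then $|u-x\cdot e|\leq\eta r$ in $B_{3r}$ for some unit vector $e$.
\end{lemma}

\begin{proof}
We take $\epsilon$ small in terms of $r$, and then $p_1$ large in terms of $\epsilon$ and $n$. We claim that there are points $y^\pm\in B_2$ with
\begin{equation}\label{e:rays}
 |y^\pm|\geq1/6,\qquad\pm u(y^\pm)\geq|y^\pm|-r^2 .
\end{equation}
If $\kappa^\alpha\geq1-3\epsilon$, this follows from \eqref{e:nondeg} on $\partial B_1$.

Otherwise $|f|\leq(1-2\epsilon)^{p-1}\leq\epsilon(1-\epsilon)^p$. Choose $z\in\overline B_{1/p}$ with $q(z)\geq1-\epsilon/2$. Let $D=B_1(z)\cap\{q>1-\epsilon\}$, and set
\[
 \tau=20C_1\epsilon,\qquad\chi=\frac{q-1+\epsilon}\epsilon,\qquad W=\Phi_z-\tau\chi+2\tau u .
\]
By \eqref{e:Lq} we have $Lq\geq-\alpha|f|$. So Lemma \ref{l:barrier} gives $LW\leq-\epsilon q^p+3\tau|f|\leq0$ in $D$, where $L$ is uniformly elliptic. Moreover $W(z)\leq p^{-2}-\tau/2+2\tau/p\leq-2\tau/5$. By the minimum principle there is $y\in\partial D$ at which
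\[
 Q_z+2\tau u\leq\tau\Big(\chi-\frac7{20}\Big).
\]
In particular $Q_z(y)\leq5\tau$, so $|u(y)|\geq|y-z|-\sqrt{5\tau}$ by \eqref{e:Qlower}. If $|y-z|<1$, then $\chi(y)=0$, and so $u(y)\leq-1/6$. If $|y-z|=1$, then $|u(y)|\geq1/2$ and $u(y)<1/2$, so again $u(y)\leq-1/6$. As $|y|\geq|u(y)|$, we may take $y^-=y$. The same argument for $-u$ gives $y^+$.

We conclude as in \cite{CEG}. Let $e^\pm=y^\pm/|y^\pm|$. Since $q\leq1$ and $|x-y^\pm|\leq|y^\pm|-x\cdot e^\pm+3|x|^2$, \eqref{e:rays} gives
\[
 x\cdot e^+-28r^2\leq u(x)\leq-x\cdot e^-+28r^2\qquad\text{in }B_{3r}.
\]
Hence $|x\cdot(e^++e^-)|\leq56r^2$ there, and $|u-x\cdot e^+|\leq84r^2=\eta r$.
\end{proof}

\subsection{Derivative lower bounds}

The next barrier is modeled on the one used by Evans and Smart \cite{ES} for flat infinity harmonic functions. Here the right hand side also lets us handle small gradients.

\begin{lemma}\label{l:ES}
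For every $q_0\in(0,1]$ there are $\eta_2>0$ and $p_2$ such that the following holds for $p\geq p_2$. Let $u>0$ be $\kappa$-normalized in $B_1$, with $q_0$ admissible. If $|u-x_n-c|\leq\eta_2$ in $B_1$ for a constant $c$, then $u_n(0)\geq q_0^2/8$.
\end{lemma}

\begin{proof}
Let $v=u-x_n-c$, and set
\[
 m=\frac{q_0^2}8,\qquad K_1=\frac{24}{q_0},\qquad K_2=8+\frac{2(2+K_1)^2}m,\qquad K_3=\frac{2K_2}{q_0^4}.
\]
Choose $\eta_2$ so that $|K_1v+K_3v^2|\leq m$ and $\beta:=K_1+2K_3v\in[K_1/2,2K_1]$. Consider
\[
 Z=u_n-2m+2|x|^2-mq^2-K_1v-K_3v^2 .
\]
Then $Z\geq0$ on $\partial B_1$, and $u_n<4m=q_0^2/2$ wherever $Z<0$. We have $Lv=f-Lx_n$ and $A\nabla v\cdot\nabla v\geq\rho(q-\nu_n)^2$. The terms of $LZ$ which are linear in $b$ are at most $(8+4K_1)\rho|b|/q$. By \eqref{e:Lx}, \eqref{e:basic} and Young's inequality,
\[
 LZ\leq\frac{5f}q+\frac{K_2\rho}{q^2}-\frac{mf^2}{p^2\rho}-\beta f\Big(1-(1-\alpha)\frac{\nu_n}q\Big)-2K_3\rho\,(q-\nu_n)^2 .
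\]

Where $Z<0$ and $q\geq q_0$, we have $\nu_n=u_n/q\leq q/2$. The last two terms then sum to at most $-K_1f/4-K_3\rho q^2/2$, and so $LZ\leq-f$. Where $q\leq q_0$, \eqref{e:small} gives $LZ\leq(5+K_2+2K_1-mp)f/q\leq-f$ for large $p$. By Lemma \ref{l:mp}, $Z(0)\geq0$, and hence $u_n(0)\geq m$.
\end{proof}

\subsection{The approximation lemma}

For very small right hand sides we use the following theorem, whose proof builds on the estimate of \cite{O} for $p=\infty$.

\begin{theorem}[{\cite[Theorem 1.1]{N}}]\label{t:nystrom}
There are $C$ and $\gamma_0\in(0,1/3)$, depending only on $n$, such that for every $p\geq2$ and every bounded $p$-harmonic function $h$ in $B_{2r}$,
\[
 r\|\nabla h\|_{L^\infty(B_r)}+r^{1+\gamma_0}[\nabla h]_{C^{0,\gamma_0}(B_r)}\leq C\osc_{B_{2r}}h .
\]
\end{theorem}

The usual bound on the distance to a $p$-harmonic function is part (a) below. It improves only by the factor $r^\alpha$ under rescaling, which is too slow for an iteration that is uniform in $p$. Part (b) repairs this.

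\begin{lemma}\label{l:approx}
Let $|\nabla u|\leq1$ and $|\Delta_pu|\leq\sigma$ in $B_1$, with $\sigma>0$. Let $h$ be $p$-harmonic in $B_{1/4}$ with $h=u$ on $\partial B_{1/4}$. Then, with $C=C(n)$:
\begin{enumerate}[(a)]
\item $|u-h|\leq C\sigma^\alpha$.
\item If $0<t\leq1/8$ and $u(x+te_n)-u(x)\geq t/4$ for all $x\in B_{1/2}$, then $|u-h|\leq C(t+5^p\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Testing with $u-h$ gives $2^{2-p}\|\nabla(u-h)\|_p^p\leq\sigma\|u-h\|_\infty$. By Morrey's inequality, $\|u-h\|_\infty\leq C\|\nabla(u-h)\|_{2n}\leq C\|\nabla(u-h)\|_p$. This proves (a).

For (b) we may assume that $u(0)=0$ and $\tau:=5^p\sigma\leq1/4$. Let $G(s)=s+\tau s^2$, and maximize
\[
 G\big(u(x-se_n)+s/4\big)-h(x)\qquad\text{over }(x,s)\in\overline B_{1/4}\times[0,t].
\]
By assumption the value at $s=t$ is at most the value at $s=0$. So there is a maximizer $(\bar x,\bar s)$ with $\bar s<t$, and then $u_n(\bar x-\bar se_n)\geq1/4$. Near $\bar x$ the function $w=G(u(\cdot-\bar se_n)+\bar s/4)$ therefore satisfies
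\[
 \Delta_pw\geq(G')^{p-2}\big(2(p-1)\tau5^{-p}-2\sigma\big)>0 .
\]
If $\bar x$ were an interior point, we would have $\nabla w(\bar x)=\nabla h(\bar x)\neq0$. Then $w-h$ would be a strict subsolution of a uniformly elliptic equation near its maximum, which is impossible. So $\bar x\in\partial B_{1/4}$, and $u-h\leq G(u)-h\leq C(t+\tau)$. The same argument for $-u(-x)$ gives the lower bound.
\end{proof}

\begin{lemma}\label{l:noncritical}
There are $\eta_0,\theta_0\in(0,1)$, depending only on $n$, with the following property. If
\[
 |\nabla u|\leq1,\qquad|u-x_n|\leq\eta_0,\qquad|\Delta_pu|\leq\theta_0^{p-1}\qquad\text{in }B_1,
\]
then $\nabla u(0)\neq0$.
\end{lemma}

\begin{proof}
We choose $\eta_0$ small and then $\theta_0$ small. Put
\[
 \eta_k=2^{-k}\eta_0,\qquad r_k=\eta_k^{2/\gamma_0},\qquad M=2+\frac2{\gamma_0},\qquad\beta=\frac{\gamma_0}{1+\gamma_0}.
\]
Let $\mathcal F_k$ be the set of pairs $(v,\ell)$, with $\ell$ affine, such that
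\[
 |\nabla v|\leq1,\qquad|v-\ell|\leq\eta_k,\qquad|\Delta_pv|\leq2^{-kM}\theta_0^{p-1}\qquad\text{in }B_1 .
\]
These sets decrease with $k$. Given $v$, let $h$ be the function from Lemma \ref{l:approx}.

\emph{Step 1.} Suppose that $(v,\ell)\in\mathcal F_k$ and
\begin{equation}\label{e:close}
 |v-h|\leq\eta_k^M\qquad\text{in }B_{1/4}.
\end{equation}
Let $\ell'$ be the first order Taylor polynomial of $h$ at $0$. By Theorem \ref{t:nystrom}, $|v-\ell'|\leq\eta_k^M+Cs^{1+\gamma_0}$ in $B_s$ for $s\leq1/8$. For $s=r_k$ this bound is $C\eta_k^2r_k\leq\eta_{k+1}r_k$. Since $r_k\leq2^{-M}$, the pair $(v(r_k\cdot)/r_k,\ \ell'(r_k\cdot)/r_k)$ belongs to $\mathcal F_{k+1}$. Taking instead $s=\eta_k^{1/(1+\gamma_0)}$ shows that $|\nabla\ell'-\nabla\ell|\leq C_2\eta_k^\beta$, with $C_2=C_2(n)$.

\emph{Step 2.} Let $a_k=\frac12+2C_2\sum_{j<k}\eta_j^\beta$, so that $a_k\leq\frac34$. We claim that \eqref{e:close} holds for every $(v,\ell)\in\mathcal F_k$ with $\partial_n\ell\geq a_k$. For $k=0$ this is Lemma \ref{l:approx}(a).

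Assume the claim for $k$, and let $(v,\ell)\in\mathcal F_{k+1}$ with $\partial_n\ell\geq a_{k+1}$. For each $x\in B_{1/2}$, the function $2v(x+\cdot/2)$ belongs to a pair in $\mathcal F_k$ with the same slope. By the induction hypothesis we may apply Step 1 to it twice, both times with index $k$. The $n$-th component of the slope stays at least $a_k\geq1/2$. Hence
\[
 v(x+te_n)-v(x)\geq t/4,\qquad t=r_k^2/2 .
\]
Lemma \ref{l:approx}(b) now gives
\[
 |v-h|\leq C\big(\eta_k^{4/\gamma_0}+5^p\theta_0^{p-1}2^{-(k+1)M}\big)\leq\eta_{k+1}^M ,
\]
because $4/\gamma_0>M$ and $5^p\theta_0^{p-1}\leq25\theta_0$. This proves the claim.

\emph{Step 3.} Starting from $(u,x_n)\in\mathcal F_0$, apply Step 1 with $k=0,1,2,\dots$ in turn. The $n$-th component of the slope never falls below $1-C_2\sum\eta_j^\beta\geq3/4$, so Step 2 allows us to continue indefinitely. Hence $u(te_n)-u(0)\geq t/2$ along a sequence $t\to0$.
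\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
If $\nabla u(x^0)\neq0$, the implicit function theorem applies. So let $x^0=0$ be a branch point. Take $\eta_0,\theta_0$ from Lemma \ref{l:noncritical}, and set
\[
 q_0=\frac{\theta_0}4,\qquad m=\frac{q_0^2}{16},\qquad d=\frac{mq_0^2}{48},\qquad\eta=\min\{\eta_0,\,d\,\eta_2\},\qquad r=\frac\eta{84},
\]
where $\eta_2$ is given by Lemma \ref{l:ES}. These numbers depend only on $n$, and we take $p_0$ large in terms of them.

\emph{Step 1. Optimal growth.} Let $S(t)=\max_{\overline B_t}q$, and fix a small $t_0>0$. For $s<t_0$, let $t$ maximize $S(t)t^{-2\alpha}$ over $[s,t_0]$. By \eqref{e:nondeg} we have $S(s)\geq cs^\alpha$, so $t\to0$ as $s\to0$. Put $R=pt$ and $v(x)=u(Rx)/(RS(3R))$. This function solves \eqref{e:main} with coefficients $RS(3R)^{1-p}\lambda_\pm(Rx)$. Let $\kappa$ be the smaller of their infima over $B_3$.

For small $s$ the function $v$ is $\kappa$-normalized in $B_3$. Its coefficients are at most $e^{p/p_0}\kappa$, by the hypothesis on $p$. Moreover $S(t)\geq(3p)^{-2\alpha}S(3R)$, by the choice of $t$. Thus Lemma \ref{l:flat} applies. After a rotation, $w(x)=v(rx)/r$ is $r\kappa$-normalized in $B_3$ and satisfies $|w-x_n|\leq\eta$ there.

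Since $\nabla w(0)=0$, Lemma \ref{l:noncritical} forces $e^{p/p_0}r\kappa>\theta_0^{p-1}$. Therefore
\begin{equation}\label{e:kappa}
 r\kappa\geq(\theta_0/2)^{p-1}.
\end{equation}
This gives $S(3R)\leq CR^\alpha$. Hence $S(s)\leq(s/t)^{2\alpha}S(t)\leq Cs^\alpha$ for all small $s$.

\emph{Step 2. A cone of monotonicity.} Fix one such $w$. Let $z\in B_2$ with $w(z)\geq2d$. Then $w(z+dx)/d$ is positive and $dr\kappa$-normalized in $B_1$. By \eqref{e:kappa}, $q_0$ is admissible for this function, and for $w$, when $p_0$ is large. Lemma \ref{l:ES} gives $w_n(z)\geq2m$. The same argument for $-w(-x)$ gives $w_n(z)\geq2m$ when $w(z)\leq-2d$.

Since $2d=mq_0^2/24$, Theorem \ref{t:meta} applies to every unit vector $e$ with $|e-e_n|\leq m$. It shows that $w_e\geq0$ in $B_1$. Hence $u_n\geq c_0q$ near $0$, and $\partial\{\pm u>0\}$ are the graphs of Lipschitz functions $\psi^\pm$ there.

\emph{Step 3. The cone is a half-space.} Let $\mathcal C$ be the set of $e\in\R^n$ such that $u_e\geq0$ in some neighborhood of $0$. It is a convex cone with nonempty interior, and $\mathcal C\neq\R^n$.

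Let $t_j\to0$. By Step 1, for a suitable constant $N$ the functions $u^j(x)=u(t_jx)/(Nt_j^{p'})$ are $\kappa'$-normalized in $B_2$ for large $j$, with $\kappa'$ fixed. They subconverge in $C^1_{\rm loc}(\R^n)$ to a function $U$, and $U_e\geq0$ for $e\in\overline{\mathcal C}$. By \eqref{e:nondeg}, both phases $\{\pm U>0\}$ have $0$ on their boundary. They are connected, by the monotonicity of $U$. In each of them $\Delta_pU$ is constant, and $\nabla U\neq0$ by Lemma \ref{l:lower}. By the strong maximum principle, for $e\in\partial\mathcal C$ the function $U_e$ is either positive or identically zero in each phase.

Suppose that $U_e$ is positive in both phases. Let $\eta'$ be the number in Theorem \ref{t:meta} for $m=1$ and some $q_0$ admissible for $\kappa'$. By compactness there is $\tau>0$ such that, for $e'$ near $e$ and $j$ large,
\[
 u^j_{e'}\geq\tau\ \text{ in }B_2\cap\{|u^j|\geq\eta'\},\qquad u^j_{e'}\geq-\tau\ \text{ in }B_2 .
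\]
The coefficients of $u^j$ have gradients tending to zero, so Theorem \ref{t:meta} applies to $e'/\tau$. It gives $e'\in\mathcal C$ for all $e'$ near $e$, which contradicts $e\in\partial\mathcal C$.

Thus $\partial\mathcal C\subset E^+\cup E^-$, where $E^\pm$ is the proper subspace of directions in which $(\pm U)_+$ is constant. As $\partial\mathcal C$ is a Lipschitz hypersurface, one of these subspaces is a hyperplane, say $E^+$. Then $\{U>0\}$ is a half-space bounded by $E^+$. If $E^-$ is also a hyperplane, then $E^-=E^+$, because the phases are disjoint. If it is not, then $\partial\mathcal C\setminus E^-$ is dense in $\partial\mathcal C$. In both cases $\partial\mathcal C\subset E^+$, so $\overline{\mathcal C}$ is a half-space.

Let $e$ be the inner unit normal of this half-space. It does not depend on the sequence $t_j$. The function $U$ depends only on $x\cdot e$ and has the same sign as $x\cdot e$. Integrating the equation with $U(0)=|\nabla U(0)|=0$ gives the limit in the statement.

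\emph{Step 4. Conclusion.} Let $z$ be a point near $0$ on the graph of $\psi^+$. We claim that the essential oscillation of $\nabla\psi^+$ on $\{|x'-z'|<s\}$ tends to zero with $s$. If $\nabla u(z)\neq0$, this follows from the implicit function theorem. If $u\geq0$ near $z$, it follows from Theorem \ref{t:bhp}. Otherwise $z$ is a branch point, and Steps 1--3 apply at $z$. They show that, in small enough neighborhoods of $z$, the function $u$ is monotone in cones arbitrarily close to a half-space. This proves the claim. Hence $\psi^+\in C^1$, and the same argument applies to $\psi^-$.
\end{proof}

\end{document}
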